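\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem*{known}{Theorem}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rema}[theo]{Remark}

\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\pr}{pr}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}^2}
\newcommand{\F}{\mathcal{F}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\p}{\partial}

\begin{document}

\title[Topological rigidity of foliations of the projective plane]
{Topological rigidity of holomorphic foliations of the projective plane
with nondiscrete holonomy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study holomorphic foliations of the complex projective plane
of degree at least two whose singular points are hyperbolic.
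We prove that if such a foliation has an algebraic leaf,
then its topological type determines it
up to projective transformations and complex conjugation.
The same holds if its leaves are dense
and its holonomy is locally nondiscrete.
This solves Ilyashenko's rigidity problem
for generic polynomial vector fields of every degree at least two.
\end{abstract}

\maketitle

\section{Introduction}
A polynomial vector field on $\C^2$ defines a holomorphic foliation of
the complex projective plane $\PP$ with finitely many singular points.
Two foliations $\F$ and $\F'$ of $\PP$ are \textit{topologically equivalent}
if a homeomorphism of $\PP$ maps the singular set of $\F$ onto that of $\F'$
and leaves onto leaves.
Projective transformations and the complex conjugation
give obvious equivalences.
We write $\overline{\F}$ for the complex conjugate of $\F$.
We call $\F$ \textit{topologically rigid} if every holomorphic foliation
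of $\PP$ which is topologically equivalent to $\F$ is the image of
$\F$ or $\overline{\F}$ under a projective transformation.

Let $\A_n$ be the set of foliations of degree $n$
which leave the line at infinity invariant.
A generic polynomial vector field of degree $n$ defines an element of $\A_n$.
Yu. Ilyashenko discovered that these foliations have
a local form of rigidity (see \cite{Il78} and Section 28 of \cite{IY}).

\begin{known}[Ilyashenko]
Let $n \ge 2$. For almost every $\F \in \A_n$ there are a neighborhood
$\mathcal{U}$ of $\F$ in $\A_n$ and a neighborhood $\mathcal{V}$ of the identity
among the homeomorphisms of $\PP$ with the following property.
If an element of $\mathcal{V}$ carries $\F$ to a foliation in $\mathcal{U}$,
then the two foliations are affinely equivalent.
\end{known}

The genericity assumption was weakened through the work of
A. Shcherbakov \cite{Sh} and I. Nakai \cite{Nak}.
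A. Lins Neto, P. Sad and B. Sc\'ardua \cite{LSS} proved rigidity
under topologically trivial deformations on an open dense subset of $\A_n$.
F. Loray and J. Rebelo \cite{LR} obtained local rigidity on a nonempty open set
of foliations of each degree at least two, with no invariant line required.

All these results concern homeomorphisms which are close to the identity
or are joined to it by a deformation.
Ilyashenko's rigidity problem asks whether such restrictions can be removed,
so that for a generic polynomial foliation
topological equivalence implies affine equivalence
(see \cite{Il08}, \cite{IM} and Section 28 of \cite{IY}).
In degree two, Ilyashenko and V. Moldavskis \cite{IM} showed that
a generic topological class contains finitely many affine classes.
V. Ram\'{\i}rez \cite{Ra} then settled this degree
by computing jets of the holonomy at infinity.

\begin{known}[Ram\'{\i}rez]
If two generic elements of $\A_2$ are topologically equivalent
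by a homeomorphism which preserves the orientation of the leaves,
then they are affinely equivalent.
\end{known}

As far as we know, the problem has remained open for every $n \ge 3$.
We solve it in all degrees, under an explicit assumption.
A singular point is \textit{hyperbolic} if the eigenvalues of a vector field
generating the foliation near it are nonzero and have a nonreal ratio.
A leaf is \textit{algebraic} if its closure is an algebraic curve.

\begin{theo}\label{t:alg}
Let $\F$ be a holomorphic foliation of $\PP$ of degree at least two
whose singular points are all hyperbolic.
If $\F$ has an algebraic leaf, then it is topologically rigid.
\end{theo}

Nothing is assumed about the second foliation or about the homeomorphism.
Applied to the line at infinity, the theorem gives the following.

\begin{coro}\label{c:poly}
Let $n \ge 2$. Outside a proper real algebraic subset of the space of
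polynomial vector fields of degree at most $n$ on $\C^2$,
the associated foliation $\F$ is topologically rigid,
and every element of $\A_n$ which is topologically equivalent to $\F$
is affinely equivalent to $\F$ or to $\overline{\F}$.
\end{coro}

The algebraic leaf serves as a source of holonomy maps close to the identity.
We say that the holonomy of $\F$ is \textit{locally nondiscrete} if,
on some transverse disc, the identity is a uniform limit of
holonomy maps different from the identity.

\begin{theo}\label{t:min}
Let $\F$ be a holomorphic foliation of $\PP$
whose singular points are all hyperbolic and whose leaves are all dense.
If the holonomy of $\F$ is locally nondiscrete,
then $\F$ is topologically rigid.
\end{theo}

This applies to the foliations of $\PP$ constructed in \cite{LR}.
Hyperbolicity of the singular points alone does not imply rigidity
(see Remark \ref{r:jou}).

The proofs have two ingredients.
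The first is the method which Y. Matsuda \cite{Ma} used to study
rotation numbers in nondiscrete groups of analytic circle diffeomorphisms,
and which goes back to Nakai \cite{Nak} and Rebelo \cite{Re}.
One conjugates maps close to the identity by powers of a contraction,
and obtains local flows in the closure of the pseudogroup.
Here these flows force a topological equivalence to be holomorphic
or antiholomorphic in the transverse direction (Proposition \ref{p:trans}).
Section 2 contains the facts on foliations needed for this,
and Section 3 contains the argument.

The second ingredient is the main new step:
a transversely holomorphic equivalence can exist only between
projectively equivalent foliations (Proposition \ref{p:main}).
From such an equivalence we build a holomorphic map near a $5$-sphere
in $\C^4$ which links a complex line.
The topology of Stein manifolds forces this map to continue analytically
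to a point of the line, and its derivative there gives
the projective transformation.
This is done in Section 4.

\section{Foliations of the projective plane with hyperbolic singular points}
We first recall some standard facts, for which we refer to \cite{Br} and
\cite{IY}. Let $\F$ be a holomorphic foliation of $\PP$ of degree $d$.
Its tangent line bundle is $\OO(1-d)$, and it has $d^2+d+1$ singular points,
counted with their Milnor numbers.
Its pullback to $\C^3 \setminus \{0\}$ is defined by a $1$-form $\Omega$
whose coefficients are homogeneous polynomials of degree $d+1$
without a common factor.
The radial vector field $R$ satisfies
\begin{equation}\label{e:euler}
i_R\Omega=0, \qquad i_R\,d\Omega=(d+2)\Omega .
\end{equation}
Let $\omega$ be a holomorphic $1$-form with isolated zeros
which defines $\F$ on an open subset of $\PP$. Over this subset we have
\begin{equation}\label{e:xi}
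\Omega=\xi\,\omega,
\end{equation}
where $\xi$ is holomorphic, nowhere zero and homogeneous of degree $d+2$.
Here and below, functions and forms on $\PP$ are identified with their
pullbacks to $\C^3 \setminus \{0\}$.

By Poincar\'e's linearization theorem, near a hyperbolic singular point
there are coordinates in which $\F$ is generated by
\begin{equation}\label{e:lin}
Z=z\p_z+\lambda w\p_w, \qquad \lambda \notin \R.
\end{equation}
We call them \textit{linear coordinates}.
In a ball around the origin, every leaf outside the axes
accumulates on both punctured axes.
Hence the axes are the only invariant irreducible germs of curves.
The holonomy of $\{w=0\}$ around the origin is
$w \mapsto e^{2\pi i\lambda}w$, and $|e^{2\pi i\lambda}| \ne 1$.

In the rest of this section all singular points of $\F$ are hyperbolic.
Then $d \ge 1$, since a foliation of degree zero is a pencil of lines.

\begin{lemm}\label{l:domega}
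The form $d\Omega$ vanishes at the origin of $\C^3$ and nowhere else.
\end{lemm}

\begin{proof}
Its coefficients are homogeneous of degree $d \ge 1$,
so it vanishes at the origin.
Over regular points it is nonzero by \eqref{e:euler}.
Over a singular point it equals $\xi\,d\omega$,
which is nonzero because the trace $1+\lambda$ of $Z$ is nonzero.
\end{proof}

\begin{lemm}\label{l:count}
If $d \ge 2$, then no invariant algebraic curve
contains all the singular points of $\F$.
\end{lemm}

\begin{proof}
Let $C$ be a reduced invariant curve of degree $m$
containing $N$ singular points of $\F$.
The singularities of $C$ are nodes, and they are singular points of $\F$.
Let $\delta$ be their number.
The normalization $\tilde C$ has Euler characteristic $3m-m^2+2\delta$.
It has at most $m$ components, so $\delta \le m(m-1)/2$.
The foliation defines a section of $T\tilde C \otimes \OO(d-1)$
with a simple zero at each of the $N+\delta$ points lying over
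singular points of $\F$, and with no other zero. Therefore
\[
N+\delta=3m-m^2+2\delta+(d-1)m .
\]
It follows that
\[
N \le \frac{m(2d+3-m)}{2} \le \frac{(d+1)(d+2)}{2} < d^2+d+1. \qedhere
\]
\end{proof}

A germ of a biholomorphism $f$ fixing $0 \in \C$ is a \textit{contraction}
if $|f'(0)|<1$.
A nonzero germ of a meromorphic $1$-form is \textit{semi-invariant}
under a group of germs if every element of the group
multiplies it by a constant.
The next proof uses the technique of extending a transverse structure from
an algebraic leaf (compare \cite{CLS92} and \cite{LSS}).

\begin{prop}\label{p:hol}
Assume that $d \ge 2$, and let $G$ be the holonomy group
of an algebraic leaf $L$.
Then $G$ contains a contraction and has no semi-invariant $1$-form.
\end{prop}

\begin{proof}
Let $C$ be the closure of $L$ and let $m$ be its degree.
The normalization $\tilde C \to \PP$ is an immersion of a connected curve.
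Its normal bundle $\mathcal{N}$ has degree $3m-\chi(\tilde C)>0$.
The normal bundle of a compact leaf is flat,
so $C$ must contain a singular point of $\F$.
A small loop in $L$ around this point, suitably oriented,
gives a contraction in $G$.

We extend the immersion to a local diffeomorphism from
a tubular neighborhood $S$ of $\tilde C$ to $\PP$,
and pull back the complex structure and the foliation to $S$.
We also choose an affine chart of $\PP$, with coordinates $(x_1,x_2)$,
which contains all the singular points.
Let $\omega$ be a polynomial $1$-form with isolated zeros
defining $\F$ in this chart.

Suppose that $G$ has a semi-invariant form.
Transporting it by holonomy, we obtain near each point of $L$
a closed meromorphic $1$-form $\beta$ which defines $\F$
and is determined up to a constant factor.
Near a singular point, take linear coordinates on $S$
in which $\tilde C=\{w=0\}$.
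The restriction of $\beta$ to a transversal $\{z=\mathrm{const}\}$
is semi-invariant under $w \mapsto e^{2\pi i\lambda}w$,
so its Laurent series has only one term.
Thus $\beta$ is a constant multiple of
\[
w^jz^{-j\lambda}\Bigl(\frac{dw}{w}-\lambda\frac{dz}{z}\Bigr)
\]
for some integer $j$.
Write $\omega=\phi\beta$ and put $\eta=d\phi/\phi$.
The form $\eta$ does not depend on the constant factor in $\beta$,
and the formula above shows that it is meromorphic at the singular points.
After shrinking $S$, we have a meromorphic $1$-form on $S$ with
\begin{equation}\label{e:eta}
d\eta=0, \qquad d\omega=\eta \wedge \omega .
\end{equation}

Every meromorphic function $a$ on $S$ is algebraic over $\C(x_1,x_2)$.
This is a classical fact (see \cite{An}), which is proved as follows.
Write $x_1$, $x_2$ and $a$ as $s_1/s_0$, $s_2/s_0$ and $s_3/s_0$,
where the $s_i$ are holomorphic sections of one line bundle $E$.
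Filtering sections by their order of vanishing along $\tilde C$, we get
\[
\dim H^0(S,E^k) \le
\sum_{j \ge 0}\dim H^0(\tilde C,E^k \otimes \mathcal{N}^{-j})=O(k^2),
\]
because $\mathcal{N}$ has positive degree.
There are more than $k^3/6$ monomials of degree $k$ in the $s_i$,
so they are linearly dependent for large $k$.
This gives an algebraic equation for $a$.

The coefficients of $\eta$ with respect to $dx_1$ and $dx_2$
therefore lie in a finite extension of $\C(x_1,x_2)$.
The trace of this extension commutes with partial derivatives.
Dividing the trace of $\eta$ by the degree of the extension,
we obtain a rational $1$-form $\eta_0$ which satisfies \eqref{e:eta}.

Near a regular point of the chart, write $\omega=u\,dy$ with $u$ nowhere zero.
The form $\eta_0-du/u$ is closed and proportional to $dy$,
so it is a meromorphic form in $y$ alone.
Hence the polar curves of $\eta_0$ in the chart are invariant.
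By Lemma \ref{l:count}, $\eta_0$ is holomorphic at some singular point of $\F$.
There \eqref{e:eta} gives $d\omega=0$, that is, $\lambda=-1$.
This contradicts hyperbolicity.
\end{proof}

\section{Nondiscrete holonomy and associated local vector fields}
A topological equivalence induces homeomorphisms between small transversals,
and these conjugate holonomy maps to holonomy maps.
This leads to the following definition, in which $h:D \to D'$ is
a homeomorphism between open subsets of $\C$.

\begin{defi}
An injective holomorphic map $\gamma$ from an open subset of $D$ into $D$ is
\textit{admissible} if $h\gamma h^{-1}$ is holomorphic.
A holomorphic vector field on an open subset of $D$ is \textit{admissible}
if all the maps of its local flow in real time are admissible.
\end{defi}

Admissible maps form a pseudogroup, and they carry
admissible vector fields to admissible vector fields.
By Weierstrass' theorem, an injective map into $D$ which is
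a locally uniform limit of admissible maps is admissible.
The following lemma is the holomorphic counterpart of Lemma 3.4 of \cite{Ma}
(see also Section 3 of \cite{Nak}).

\begin{lemm}\label{l:flow}
Let $\gamma_n$ be admissible maps on an open set $U$,
and let $\varepsilon_n$ be positive numbers tending to zero.
If $(\gamma_n-\id)/\varepsilon_n$ converges locally uniformly to $v$,
then the vector field $v(z)\p_z$ is admissible.
\end{lemm}

\begin{proof}
Let $\varphi^t$ be its local flow.
Fix $t>0$ and a compact set on which the flow is defined up to time $t$.
On a compact neighborhood of the trajectories we have
$\gamma_n=\varphi^{\varepsilon_n}+o(\varepsilon_n)$,
and the derivative of $\varphi^{\varepsilon_n}$ is $1+O(\varepsilon_n)$.
As long as it is small, the uniform distance $e_j$ between
$\gamma_n^j$ and $\varphi^{j\varepsilon_n}$ therefore satisfies
$e_{j+1} \le (1+O(\varepsilon_n))e_j+o(\varepsilon_n)$.
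By induction, $e_j=o(1)$ uniformly for $j \le t/\varepsilon_n$.
Hence $\gamma_n^{[t/\varepsilon_n]}$ converges to $\varphi^t$.
Negative times are obtained by taking inverses.
\end{proof}

\begin{lemm}\label{l:four}
Suppose that a connected open set $U \subset D$ carries
four admissible vector fields which are linearly independent over $\R$.
Then $h$ is holomorphic or antiholomorphic on $U$.
\end{lemm}

\begin{proof}
Replacing $h$ by $\bar h$ if necessary,
we assume that $h$ preserves the orientation on $U$.
Let $v_1, v_2$ be two of the fields and let
$\varphi_1^t, \varphi_2^t$ be their local flows.
Then $\psi_i^t=h\varphi_i^th^{-1}$ is a continuous local flow
of holomorphic maps.
Such a flow is generated by a holomorphic vector field.
Indeed, for small $\varepsilon$ the holomorphic map
$M=\varepsilon^{-1}\int_0^\varepsilon \psi_i^t\,dt$
is close to the identity near a given point, hence locally invertible, and
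$M\psi_i^s=\varepsilon^{-1}\int_s^{s+\varepsilon}\psi_i^t\,dt$
is continuously differentiable in $s$.

Let $K$ be the set of points at which the values of $v_1$ and $v_2$
are linearly dependent over $\R$.
The meromorphic function $v_2/v_1$ is not a real constant.
Thus, outside a discrete set, $K$ is empty or a smooth real analytic curve.
For $x \in U \setminus K$, the formula
\[
h(\varphi_1^s\varphi_2^t(x))=\psi_1^s\psi_2^t(h(x))
\]
shows that $h$ is real analytic near $x$.
Since $h$ is a homeomorphism, its Jacobian is nonzero
on a dense open subset of $U \setminus K$.

Suppose that on some disc in $U \setminus K$ the derivative of $h$
is invertible and is not a similarity.
The directions of maximal stretching form a real analytic line field
on this disc. It is invariant under admissible maps,
since these maps and their conjugates by $h$ are conformal.
Its angle $\vartheta$ thus satisfies
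$\vartheta \circ \gamma=\vartheta+\arg\gamma'$ modulo $\pi$
for every admissible $\gamma$ between open subsets of the disc.
Note that $\arg\gamma'$ is harmonic.

If $\Delta\vartheta$ is nonzero on a smaller disc,
then the four fields are Killing fields of
the metric $|\Delta\vartheta|\,|dz|^2$ there.
If $\vartheta$ is harmonic, then the line field is horizontal
in some local holomorphic coordinate $u$,
and the four fields have the form $(au+b)\p_u$ with $a \in \R$ and $b \in \C$.
In both cases they lie in a real vector space of dimension at most three,
which is impossible.

Therefore $h$ is holomorphic on $U \setminus K$.
Analytic arcs and isolated points are removable for continuous functions,
so $h$ is holomorphic on $U$.
\end{proof}

We now construct admissible vector fields in two ways,
corresponding to Propositions 3.7 and 3.9 of \cite{Ma}.
Let $f$ be an admissible contraction.
Using Koenigs' theorem and shrinking $D$, we may assume that
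$D$ is a round disc centered at $0$ and that $f(z)=\mu z$ is admissible on $D$,
where $0<|\mu|<1$.
We denote by $\frac12D$ the concentric disc of half the radius.

\begin{lemm}\label{l:fields}
In this situation the following hold.
\begin{enumerate}
\item If $g(z)=z+az^{k+1}+\cdots$ is admissible near $0$,
where $a \ne 0$ and $k \ge 1$, then $az^{k+1}\p_z$ is admissible on $\frac12D$.
\item If admissible maps $\gamma_n$ with $\gamma_n(0) \ne 0$
converge uniformly to the identity near $0$,
then some nonzero constant field $a\p_z$ is admissible on $\frac12D$.
\end{enumerate}
\end{lemm}

\begin{proof}
(1) For large $n$ the map $g_n=f^{-n}gf^n$ is admissible on $\frac12D$, and
\begin{equation}\label{e:ren}
\mu^{-kn}(g_n(z)-z) \longrightarrow az^{k+1}
\end{equation}
uniformly. We pass to a subsequence along which $(\mu/|\mu|)^{kn}$ tends to $1$,
and apply Lemma \ref{l:flow} with $\varepsilon_n=|\mu|^{kn}$.

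(2) Fix a small $\delta>0$. Choose integers $m_n$ such that
$c_n=\mu^{-m_n}\gamma_n(0)$ satisfies $|\mu|\delta<|c_n| \le \delta$.
Then $m_n$ tends to infinity.
The derivatives of $\gamma_n$ converge to $1$ near $0$, so
\[
f^{-m_n}\gamma_nf^{m_n}(z)=z+c_n+o(1)
\]
uniformly on $\frac12D$.
A subsequence converges to an admissible translation of $\frac12D$
by a nonzero number of modulus at most $\delta$.
We let $\delta$ tend to zero along a sequence for which the directions
of these translations converge, and apply Lemma \ref{l:flow}.
\end{proof}

The following consequence is a special case of the rigidity theorem of
Shcherbakov \cite{Sh} and Nakai \cite{Nak}.
We include its proof, which is now short.

\begin{coro}\label{c:germ}
Let $G$ be a group of germs of admissible maps fixing $0$.
If $G$ contains a contraction and has no semi-invariant $1$-form,
then $h$ is holomorphic or antiholomorphic near $0$.
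\end{coro}

\begin{proof}
We linearize a contraction $f \in G$ as above.
Let $G_1$ be the normal subgroup of elements tangent to the identity.
We say that $z+az^{k+1}+\cdots$ has level $k$ if $a \ne 0$.
The commutator of elements of levels $k \ne l$ has level $k+l$.
The commutator of two elements of level $k$ is trivial
or has level greater than $2k$.

If $G_1$ is trivial, then every element of $G$ commutes with $f$ and is linear.
Then $dz/z$ is invariant, contrary to the assumption.

Suppose that exactly one level $k$ occurs, and take $g \in G_1$ of this level.
The group $G_1$ is abelian, so its elements commute with every $f^{-n}gf^n$.
By \eqref{e:ren} they preserve $v=z^{k+1}\p_z$.
For $\gamma \in G$, the field $\gamma_*v$ is also preserved by $G_1$.
The quotient $\gamma_*v/v$ is thus a germ of a holomorphic function
invariant under $g$. It is constant, because $g$ has infinite order.
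Hence $dz/z^{k+1}$ is semi-invariant, again contrary to the assumption.

So two different levels occur, and by taking commutators
we find infinitely many.
Lemma \ref{l:fields} (1) and Lemma \ref{l:four} give the conclusion.
\end{proof}

By a \textit{local first integral} of a foliation we mean
a holomorphic submersion to $\C$, defined near a regular point,
which is constant on the plaques.
A topological equivalence $h$ from $\F$ to $\F'$ is
\textit{transversely holomorphic} at a regular point $x$ if $y' \circ h$ is
holomorphic near $x$ for a local first integral $y'$ of $\F'$ at $h(x)$.
In this case $y' \circ h$ is a local first integral of $\F$.
The set of such points $x$ is open and is a union of leaves.

\begin{prop}\label{p:trans}
Let $\F$ satisfy the assumptions of Theorem \ref{t:alg} or of
Theorem \ref{t:min}, and let $h$ be a topological equivalence
from $\F$ to a holomorphic foliation $\F'$.
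Then $h$ or its composition with the complex conjugation
is transversely holomorphic at every regular point.
\end{prop}

\begin{proof}
The regular set is connected.
After composing with the conjugation if necessary, we may therefore assume
that $h$ preserves the transverse orientation everywhere.
Let $\mathcal{T}$ be the set of points
at which $h$ is transversely holomorphic.

\medskip
\noindent
Case 1. The degree is at least two and $\F$ has an algebraic leaf $L$.

By Proposition \ref{p:hol} and Corollary \ref{c:germ},
$\mathcal{T}$ contains $L$.
Let $p$ be a singular point on the curve $C=\overline L$.
The leaves near $p$ outside the axes accumulate on $L$,
so they lie in $\mathcal{T}$.
By Riemann's removable singularity theorem on a transversal,
both punctured axes lie in $\mathcal{T}$ as well.
Thus $\mathcal{T}$ contains all regular points of a neighborhood of $C$.

If a leaf were not contained in $\mathcal{T}$, its closure $K$ would be
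a compact subset of the affine surface $\PP \setminus C$.
Through every point of $K$ there passes a holomorphic disc contained in $K$:
a plaque at a regular point, and an axis at a singular point.
A strictly plurisubharmonic function on $\PP \setminus C$ then has
no maximum on $K$, which is absurd.

\medskip
\noindent
Case 2. All leaves are dense and the holonomy is locally nondiscrete.

It is enough to show that $\mathcal{T}$ is nonempty.
Take linear coordinates at a singular point,
scaled so that they are defined near the closed unit bidisc.
Let $D_1 \subset \{z=1\}$ and $D_2 \subset \{w=1\}$ be small discs
centered on the axes, with coordinates $w$ and $z$ respectively.
Each carries a linear contraction which is a holonomy map.

The leaf through the center $0$ of $D_1$ is dense.
Hence there are holonomy maps $\gamma_n \ne \id$
which converge to the identity near $0$.
We claim that they can be chosen with $\gamma_n(0) \ne 0$.
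Suppose that they all fix $0$.
If they are all linear, they move every point other than $0$.
If one is not linear, its commutator $g$ with the contraction $f$
is tangent to the identity and nontrivial.
By \eqref{e:ren}, the maps $f^{-n}gf^n$ converge to the identity
and move any given point other than $0$ for large $n$.
The leaf through $0$ meets $D_1$ at other points arbitrarily close to $0$.
In both situations, conjugating by a holonomy map from $0$ to such a point
proves the claim.

By Lemma \ref{l:fields} (2), a nonzero field $a\p_w$ is admissible
on $\frac12D_1$.
In the same way, a nonzero field $b\p_z$ is admissible on $\frac12D_2$.
Since $\lambda \notin \R$, there is $t \in \C$ for which
both $e^t$ and $e^{-\lambda t}$ are as small as we wish.
The flow of $Z$ along the segment $[0,t]$ joins $(1,e^{-\lambda t})$
to $(e^t,1)$ inside the closed bidisc.
So a branch of $z=w^{-1/\lambda}$ is a holonomy map
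from a disc in $\frac12D_1 \setminus \{0\}$ into $\frac12D_2$.
It pulls $b\p_z$ back to the admissible field
$-\lambda b\,w^{1+1/\lambda}\p_w$.
Using the flow of $a\p_w$, we see that on a smaller disc the fields
\[
-\lambda b\,(w+sa)^{1+1/\lambda}\p_w
\]
are admissible for all small real $s$.
They are linearly independent, since their analytic continuations
have different branch points.
By Lemma \ref{l:four}, $\mathcal{T}$ contains this disc.
\end{proof}

\section{Proof of Theorems \ref{t:alg} and \ref{t:min}
and Corollary \ref{c:poly}}
By Proposition \ref{p:trans}, both theorems follow from the next proposition.

\begin{prop}\label{p:main}
Let $\F$ and $\F'$ be holomorphic foliations of $\PP$,
and assume that all singular points of $\F$ are hyperbolic.
If some topological equivalence $h$ from $\F$ to $\F'$ is
transversely holomorphic at every regular point,
then a projective transformation carries $\F$ to $\F'$.
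\end{prop}

For deformations, statements of this kind follow from the triviality of
unfoldings, which rests on the vanishing of a first cohomology group
(see \cite{CL}, \cite{GM} and \cite{LSS}).
A similar vanishing is used in Lemma \ref{l:psi}.
The absence of a deformation is overcome by Lemma \ref{l:stein}.

We keep the assumptions of Proposition \ref{p:main} until it is proved.
A prime marks objects attached to $\F'$.
We first describe $h$ near the singular points.

\begin{lemm}\label{l:sing}
For every singular point $p$ of $\F$,
the singular point $h(p)$ of $\F'$ is hyperbolic.
There are linear coordinates at $p$ and at $h(p)$, with the same $\lambda$,
in which
\[
h(z,w)=(e^{T}z,\,e^{\lambda T}w)
\]
for a continuous function $T=T(z,w)$ on a punctured neighborhood of the origin.
\end{lemm}

\begin{proof}
The Milnor number of an isolated singular point of a holomorphic vector field
in dimension two is invariant under topological equivalence
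(Theorem A of \cite{CLS84}).
Hence a vector field $Z'$ generating $\F'$ at $h(p)$
has nonzero eigenvalues $\lambda_1$ and $\lambda_2$.
By the Remmert--Stein theorem, the image under $h$ of an axis at $p$
is an irreducible invariant analytic curve through $h(p)$.
Since $h$ is transversely holomorphic,
the multiplier of its holonomy does not have modulus one.

Let $k$ be the multiplicity of this curve and let $s$ be a Puiseux parameter.
Comparing terms of lowest order, we see that $Z'$ restricts to
$(\sigma s+\cdots)\p_s$, where $k\sigma$ is one of the eigenvalues.
By Liouville's formula the multiplier equals
\[
\exp\oint \operatorname{div}Z'\,\frac{ds}{\sigma s+\cdots}
=\exp\frac{2\pi i(\lambda_1+\lambda_2)}{\sigma}.
\]
This would have modulus one if $\lambda_1/\lambda_2$ were real.
So $h(p)$ is hyperbolic.

Choose linear coordinates $(z,w)$ and $(z',w')$,
with ratios $\lambda$ and $\lambda'$, so that $h$ maps the germs
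$\{z=0\}$ and $\{w=0\}$ onto $\{z'=0\}$ and $\{w'=0\}$ respectively.
Let $B$ be a small ball around $p$.
Near a point of the punctured axis $\{w=0\}$, the functions
$wz^{-\lambda}$ and $(w'z'^{-\lambda'}) \circ h$ are local first integrals
vanishing on this axis.
Hence $(w' \circ h)/w$ extends to a continuous nowhere zero function
on $B \setminus \{p\}$. The same is true of $(z' \circ h)/z$.
As $B \setminus \{p\}$ is simply connected, we can write
\[
z' \circ h=e^{T_1}z, \qquad w' \circ h=e^{T_2}w
\]
with $T_1$ and $T_2$ continuous on $B \setminus \{p\}$.

Put $H=T_2-\lambda'T_1$. Outside the axes we have, for suitable branches,
\[
\log w-\lambda'\log z+H=(\log w'-\lambda'\log z') \circ h,
\]
and the right hand side is a local first integral of $\F$.
Thus $H$ is holomorphic outside the axes.
By the theorems of Riemann and Hartogs it extends holomorphically to $B$.
Applying $Z$ to the last equation gives $\lambda-\lambda'+Z(H)=0$.
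Evaluation at $p$ shows that $\lambda=\lambda'$.
Then $Z(H)=0$, so $H$ is constant, because $i+\lambda j \ne 0$
for integers $(i,j) \ne (0,0)$.
After replacing $w'$ by $e^{-H}w'$ we have $T_2=\lambda T_1$.
\end{proof}

The two foliations have the same number of singular points,
all of Milnor number one. Hence they have the same degree $d$.
Lemma \ref{l:domega} applies to both $\Omega$ and $\Omega'$.

Next we modify $h$ along the leaves.
In the coordinates of Lemma \ref{l:sing}, take a round ball $B'$ around $h(p)$,
and a round ball $B$ of smaller radius around $p$ with $h(B) \subset B'$.
Let $\chi:B \to [0,1]$ be a continuous function which is
$0$ near $p$ and $1$ near $\p B$. On $B$ we put
\[
g(z,w)=(e^{\chi T}z,\,e^{\lambda\chi T}w).
\]
This point lies in $B'$, since $|e^{sT}z|^2+|e^{\lambda sT}w|^2$
is a convex function of $s \in [0,1]$.
We do this at every singular point, with disjoint balls,
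and put $g=h$ elsewhere.
The continuous map $g:\PP \to \PP$ need not be injective,
but it has the following properties.
\begin{itemize}
\item[(a)] Near each singular point, $g$ is a biholomorphism
carrying $\F$ to $\F'$.
\item[(b)] The map $g$ sends regular points to regular points.
If $y'$ is a local first integral of $\F'$,
then $y' \circ g$ is a local first integral of $\F$.
\end{itemize}
To check (b) near a point $x_0 \in B \setminus \{p\}$, observe that
$y' \circ g$ does not change if the function $\chi T$
is replaced by its value at $x_0$.

Let $\pr:\C^3 \times \C \to \C^3$ be the projection,
and let $S^5$ be the unit sphere of $\C^3$.

\begin{lemm}\label{l:psi}
There are a continuous function $\tau:S^5 \to \C$,
a connected open neighborhood $W$ of its graph in $\C^3 \times \C$,
and a holomorphic map $\Psi:W \to \C^3$ such that
$\Psi^*\Omega'=\pr^*\Omega$.
\end{lemm}

\begin{proof}
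We first lift $g$ to $\C^3 \setminus \{0\}$.
Near a regular point, take a local first integral $y'$ of $\F'$ and put
$y=y' \circ g$, $\omega'=dy'$ and $\omega=dy$.
Near a singular point, take a form $\omega'$ with an isolated zero
defining $\F'$ and put $\omega=g^*\omega'$.
In both cases write $\Omega=\xi\omega$ and $\Omega'=\xi'\omega'$
as in \eqref{e:xi}.
For $x \in \C^3 \setminus \{0\}$ consider the conditions
\[
[x']=g([x]), \qquad \xi'(x')=\xi(x)
\]
on $x' \in \C^3 \setminus \{0\}$.
They do not depend on the choice of $\omega'$, since multiplying $\omega'$
by a function $u$ multiplies $\omega$ by $u \circ g$.
Their solutions form a covering of $\C^3 \setminus \{0\}$ with $d+2$ sheets.
The base is simply connected, so there is a continuous solution
$x'=\hat g(x)$.

Define a holomorphic vector field $V$ on $\C^3$ by
$d\Omega'=i_V(dx_0 \wedge dx_1 \wedge dx_2)$.
It has no zero outside the origin.
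We have $i_V\,d\Omega'=0$, and hence $i_V\Omega'=0$ by \eqref{e:euler}.
By a flow box we mean a chart $(P,s)$ of $\C^3 \setminus \{0\}$,
with values in a polydisc of $\C^2 \times \C$, in which $V=\p_s$.
In a flow box we have $\Omega'=P^*\alpha$ for a holomorphic $1$-form $\alpha$
in two variables, and $d\alpha$ is nowhere zero.

We claim that for every flow box
\begin{equation}\label{e:box}
P \circ \hat g \ \text{ is holomorphic and } \
(P \circ \hat g)^*\alpha=\Omega .
\end{equation}
This statement is local and does not depend on the flow box.
Over a neighborhood of a singular point, $\hat g$ is holomorphic by (a)
and satisfies $\hat g^*\Omega'=\xi\omega=\Omega$.
Over a regular point we have $d\Omega'=d\xi' \wedge dy' \ne 0$,
so we may take $P=(\xi',y')$ and $\alpha=\xi'dy'$.
Then $P \circ \hat g=(\xi,y)$, and the claim follows.

Cover $\C^3 \setminus \{0\}$ by open sets $U_i$ such that
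$\hat g(U_i)$ lies in a flow box $(P_i,s_i)$.
The functions $a_i=s_i \circ \hat g$ are continuous.
The difference $s_i-s_j$ is annihilated by $V$,
so it is locally a holomorphic function of $P_i$.
By \eqref{e:box}, $a_i-a_j$ is holomorphic on $U_i \cap U_j$.
A theorem of H. Cartan \cite{Ca} states that
$H^1(\C^3 \setminus \{0\},\OO)=0$.
Hence there are holomorphic functions $b_i$ on $U_i$ with $a_i-a_j=b_i-b_j$.
The functions $a_i-b_i$ fit together into a continuous function $\tau$
on $\C^3 \setminus \{0\}$.

Let $\varphi^t$ be the local flow of $V$ in complex time.
For small $\varepsilon>0$ we put
\[
W=\{(x,t) \mid \tfrac12<|x|<2,\ |t-\tau(x)|<\varepsilon\}, \qquad
\Psi(x,t)=\varphi^{t-\tau(x)}(\hat g(x)).
\]
By compactness we can choose $\varepsilon$ so that, near each point of $W$,
the flow in this formula stays in one of the chosen flow boxes.
In that flow box
\[
\Psi(x,t)=\bigl(P_i(\hat g(x)),\ t+b_i(x)\bigr).
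\]
By \eqref{e:box}, $\Psi$ is holomorphic and $\Psi^*\Omega'=\pr^*\Omega$.
\end{proof}

We need two classical theorems (see Chapter V of \cite{Ho}).
First, every connected open set $W \subset \C^n$ has an envelope of holomorphy.
This is a connected Stein manifold $\widehat W$ containing $W$
as an open subset, with a local biholomorphism $q:\widehat W \to \C^n$
extending the inclusion, such that every holomorphic function on $W$
extends to $\widehat W$.
Second, a Stein manifold of dimension $n$ has no cohomology
with complex coefficients in degrees greater than $n$.
The idea of forcing analytic continuation by the topology of the envelope
appears, for surfaces, in the work of S. Nemirovski \cite{Ne}.

\begin{lemm}\label{l:stein}
There is a germ of a holomorphic map $\Phi:(\C^3,0) \to \C^3$
such that $\Phi^*\Omega'=\Omega$.
\end{lemm}

\begin{proof}
Let $q:\widehat W \to \C^4$ be the envelope of holomorphy
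of the domain $W$ in Lemma \ref{l:psi}.
The map $\Psi$ extends to $\widehat W$, and by the identity theorem
the extension satisfies $\Psi^*\Omega'=(\pr \circ q)^*\Omega$.

Suppose that $\pr \circ q$ omits the origin.
Then the inclusion of $S^5$ in $\C^3 \setminus \{0\}$ is the composition
\[
S^5 \xrightarrow{\ x \mapsto (x,\tau(x))\ } \widehat W
\xrightarrow{\ \pr \circ q\ } \C^3 \setminus \{0\}.
\]
This inclusion is nonzero on cohomology of degree five.
But $H^5(\widehat W;\C)=0$, since $\widehat W$ is Stein of dimension four.
This is a contradiction.

So $q$ takes a value $(0,t_0)$.
With a local inverse $q^{-1}$ at this value, we put
$\Phi(x)=\Psi(q^{-1}(x,t_0))$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:main}]
We first show that $\Phi(0)=0$.
Otherwise we take a flow box $(P,s)$ around $\Phi(0)$
and put $Q=P \circ \Phi$.
Then $d\Omega=Q^*d\alpha$, and $d\alpha$ is nowhere zero.
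So $d\Omega$ vanishes exactly where the Jacobian matrix of $Q$
has rank at most one.
The $2 \times 3$ matrices of rank at most one form
an irreducible variety of codimension two.
Its inverse image under a holomorphic map has codimension at most two
at each of its points.
The zero of $d\Omega$ at the origin of $\C^3$ is therefore not isolated,
contrary to Lemma \ref{l:domega}.

Let $A$ be the derivative of $\Phi$ at the origin.
The forms $\Omega$ and $\Omega'$ are homogeneous of the same degree.
The terms of lowest order in $\Phi^*\Omega'=\Omega$ thus give
\[
A^*\Omega'=\Omega .
\]
Since $d\Omega'$ vanishes at the origin,
$d\Omega=A^*d\Omega'$ vanishes at every point of the kernel of $A$.
By Lemma \ref{l:domega}, $A$ is invertible.
The induced projective transformation carries $\F$ to $\F'$.
\end{proof}

This completes the proof of Theorems \ref{t:alg} and \ref{t:min}.

\begin{proof}[Proof of Corollary \ref{c:poly}]
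The fields which define an element of $\A_n$ whose singular points
all have nonzero eigenvalues form a Zariski open set.
It is nonempty, as it contains $(x^n-x)\p_x+(y^n-y)\p_y$.
In this set, having a real ratio of eigenvalues at some singular point
is a semialgebraic condition.
It holds on a set with empty interior,
because the ratio at any given singular point can be varied.
At a finite point we add terms of degree one vanishing at that point.
At a point at infinity, which we may place in the direction of the $x$-axis,
we add a multiple of $x^{n-1}y\,\p_y$.

The invariance of a given affine line imposes $n+1$ independent
linear conditions on the field, and lines depend on two parameters.
So the fields with an invariant affine line lie in an algebraic subset
of codimension at least $n-1 \ge 1$.

Hence, outside a proper real algebraic subset,
$\F$ belongs to $\A_n$, has only hyperbolic singular points,
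and has no invariant line other than the line at infinity.
It is topologically rigid by Theorem \ref{t:alg}.
A projective transformation which carries $\F$ or $\overline{\F}$
to an element of $\A_n$ must preserve the line at infinity, so it is affine.
\end{proof}

\begin{rema}\label{r:jou}
Jouanolou's foliation of degree two has only hyperbolic singular points
and has no algebraic leaf.
A. Alvarez and B. Deroin \cite{AD} proved that it is structurally stable.
Foliations of degree two depend on $14$ complex parameters
and the projective group has dimension $8$,
so this foliation is not topologically rigid.
Thus the algebraic leaf cannot be omitted from Theorem \ref{t:alg}.
Proposition \ref{p:main} still applies to this foliation.
It shows that an equivalence with a projectively different foliation
is never transversely holomorphic.
\end{rema}

\end{document}
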